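\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}

\title[Spectral bands for kinetic Brownian motion]{Spectral bands and trace formula\\for a strictly hypoelliptic kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}

\begin{document}

\begin{abstract}
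We study kinetic Brownian motion on an arbitrary closed Riemannian manifold, at a fixed noise level. Near the imaginary axis, its spectrum splits into parabolic bands, each of which obeys a Weyl law. The first band is an asymptotic copy of the Laplace spectrum, eigenvalue by eigenvalue, and the first geometric correction is the Ricci curvature. Hence the trace of the kernel determines the volume, the total scalar curvature and, generically, the lengths of the closed geodesics. This trace is smooth, but it fails to be analytic at those lengths.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $d\geq2$, and $SM$ its unit tangent bundle. Kinetic Brownian motion is the diffusion $p_t=(x_t,v_t)$ on $SM$ with generator
\[ L=X+\tfrac12\Delta_V, \]
where $X$ generates the geodesic flow and $\Delta_V$ is the Laplacian of the fibres. The point $x_t$ travels at unit speed while its direction performs a Brownian motion. Any other noise intensity reduces to this one by rescaling $g$. The process has a smooth density $u_t(p_0,p)$ for the Liouville measure, but only thanks to the drift: it is strictly hypoelliptic.

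Perruchaud \cite{Per} obtained the small time expansion of $u_t$ in the plane. He raised the question of the geometry that such a kernel encodes, and expected curvature to appear for the motion on a surface. For Brownian motion, the classical way to extract geometry from the kernel is through its trace and spectrum. We carry out this programme for kinetic Brownian motion. Let $\Sigma$ be the family of eigenvalues of
\[ P:=-L^*=X-\tfrac12\Delta_V, \]
repeated according to algebraic multiplicity. It lies in $\{\Re z\geq0\}$ and is invariant under conjugation. It determines, and is determined by, the heat trace
\begin{equation}\label{eq:trace}
\Theta(t):=\int_{SM}u_t(p,p)\,dp=\sum_{z\in\Sigma}e^{-tz}.
\end{equation}

For an integer $n\geq0$, set $\mu_n=n+\frac{d-1}2$ and define the $n$-th band as
\[ \Sigma_n=\Big\{z\in\Sigma:\ \Im z>0,\ \Big|\frac{\Re z}{\sqrt{\Im z/2}}-\mu_n\Big|<\frac12\Big\}. \]

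\begin{maintheorem}\label{A}
For every $K>0$, all but finitely many eigenvalues with $\Im z>0$ and $\Re z\leq K\sqrt{\Im z}$ belong to a band. For each $n$ we have $\Re z=\mu_n\sqrt{\Im z/2}+O(1)$ on $\Sigma_n$, and
\[ \#\{z\in\Sigma_n:\Im z\leq R\}\sim\binom{n+d-2}{n}\frac{|B^d|\operatorname{Vol}(M)}{(2\pi)^d}R^d\qquad(R\to\infty), \]
where $|B^d|$ is the volume of the Euclidean unit ball.
\end{maintheorem}

The first band $\Sigma_0$ can be described much more precisely. Let $\omega_1\leq\omega_2\leq\cdots$ be the eigenvalues of $\Lambda=\sqrt{-\Delta_g}$. Write $\hat\xi=\xi/|\xi|$, and set
\begin{gather*}
c=e^{-i\pi/4},\qquad b_0=\frac{(d-1)(5-3d)}{32},\qquad b_1=\frac{(d-1)(2d^2-13d+17)}{512},\\
\lambda(k)=ik+\mu_0c\sqrt k+b_0.
\end{gather*}
The following is our main result.

\begin{maintheorem}\label{B}
There is a pseudodifferential operator $Q$ on $M$, of order $-1/2$ and principal symbol
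\[ q(x,\xi)=c\,\big(b_1-\tfrac14\Ric_x(\hat\xi,\hat\xi)\big)|\xi|^{-1/2}, \]
with the following properties. The eigenvalues $k_j$ of $\Lambda+Q$ can be enumerated so that
\[ k_j=\omega_j+O\big(\omega_j^{-1/2}\log\omega_j\big), \]
and $\Sigma_0$ coincides with the family $(\lambda(k_j))_j$, multiplicities included, up to finitely many terms.
\end{maintheorem}

In particular, the eigenvalues of the first band are $\lambda(\omega_j)+o(1)$. By Theorems \ref{A} and \ref{B}, $\Sigma$ determines the dimension, the volume, and all but finitely many of the $k_j$.
\medskip

To go further, let $\mathcal L$ be the set of lengths of closed geodesics. Call $T\in\mathcal L$ nondegenerate if, for every closed geodesic $\gamma$ of length $T$, the linearised Poincar\'e map $\mathsf P_\gamma$ does not have the eigenvalue $1$. The coefficient of Duistermaat and Guillemin \cite{DG} is then
\[ \mathsf a_T=\sum_\gamma\frac{i^{m_\gamma}\,T^\sharp_\gamma}{|\det(I-\mathsf P_\gamma)|^{1/2}}, \]
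where $\gamma$ runs over the oriented closed geodesics of length $T$, with primitive length $T^\sharp_\gamma$ and Maslov index $m_\gamma$. It is nonzero when $\gamma$ is unique up to orientation. For a generic metric, every length is nondegenerate and of this kind.

\begin{maintheorem}\label{C}
The numbers $k_j$ satisfy
\[ \lim_{t\to0^+}t^{d-3/2}\,\Im\sum_je^{-tk_j}
=\frac{\Gamma(d-\frac12)\,|\mathbb S^{d-1}|}{\sqrt2\,(2\pi)^d}\int_M\Big(b_1-\frac{\operatorname{Scal}}{4d}\Big). \]
The distribution $\sum_je^{-itk_j}$ is smooth on $(0,\infty)\setminus\mathcal L$. If $T\in\mathcal L$ is nondegenerate and $\chi\in C_c^\infty(\mathbb R)$ is supported close to $T$, then
\begin{equation}\label{eq:DG}
\sum_j\int\chi(t)e^{it(\tau-k_j)}dt=e^{iT\tau}\chi(T)\,\mathsf a_T+O(\tau^{-1/2})\qquad(\tau\to+\infty).
\end{equation}
\end{maintheorem}

So the kernel determines the total scalar curvature, hence the Euler characteristic of a surface, and generically the whole set $\mathcal L$. Closed geodesics can even be seen directly on the heat trace.

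\begin{maintheorem}\label{D}
The function $\Theta$ is of Gevrey class $2$ on $(0,\infty)$. If $T\in\mathcal L$ is nondegenerate and $\mathsf a_T\neq0$, then $\Theta$ is not of Gevrey class $s$ near $T$ for any $s<2$. In particular it is not analytic at $T$.
\end{maintheorem}

This has no counterpart for symmetric elliptic or sub-elliptic diffusions on closed manifolds, whose heat traces are analytic for $t>0$. We do not prove that $\Theta$ is analytic off $\mathcal L$, and we do not describe the eigenvalues lying outside the parabolic regions of Theorem \ref{A}.

\subsection{Geometry of the bands}

It is shown in \cite{Per} that, at time $t$, the planar process fluctuates by $t^{1/2}$ in angle, by $t^{3/2}$ across its trajectory and by $t^2$ along it. At these scales it looks like the diffusion obtained by expanding the drift to second order in the angle.

Consider a wave of large frequency $|\xi|$. It resolves the last of these scales at time $t=|\xi|^{-1/2}$, and it is quickly damped unless $v$ is within $|\xi|^{-1/4}$ of its direction. In Fourier variables, the approximate diffusion is a complex harmonic oscillator. Its levels are spaced by $|\xi|^{1/2}$, and they are the bands. The transverse scale is $|\xi|^{-3/4}$. Over such a distance, curvature changes the frequency by $|\xi|\cdot|\xi|^{-3/2}$, which explains the order of $Q$.

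\subsection{State of the art}

Kinetic Brownian motion interpolates between the geodesic flow and Brownian motion \cite{ABT,Li}. To our knowledge, its eigenvalues had been located only in the two corresponding limits, and in bounded regions of the plane.
\begin{itemize}
\item As the noise vanishes, Drouot \cite{Drouot} proved that in negative curvature they converge to the Pollicott--Ruelle resonances. Related subelliptic estimates are due to Smith \cite{Smith}.
\item As the noise grows, the rescaled eigenvalues converge to those of the Laplacian. This is due to Kolb, Weich and Wolf \cite{KWW} for surfaces of constant curvature and to Ren and Tao \cite{RT} in general. The analogous limit for the hypoelliptic Laplacian is treated in \cite{BL}. On locally symmetric spaces, Bismut \cite{Bismut} used that operator to evaluate the orbital integrals of the Selberg trace formula.
\item Small time results for strictly hypoelliptic kernels include \cite{Franchi,Paoli,Per}. Curvature terms were identified in \cite{BP} for linear drifts.
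\end{itemize}
We know of no earlier band structure, Weyl law or trace formula for this process at fixed noise on a general manifold. The closest analogue is the band structure that Faure and Tsujii \cite{FT} found for contact Anosov flows. There the bands come from hyperbolicity, whereas here they come from the noise and need no assumption on $g$.

Several tools are borrowed. We quantise in normal coordinates following Widom \cite{Widom}, with symbols modelled on Hermite operators \cite{BdM}. The order-by-order reduction is of adiabatic type, as in \cite{NS}. Comparison with a flat model on small balls goes back, for kinetic operators, to Lebeau \cite{Lebeau}. The matching of eigenvalues adapts an argument of Kahan \cite{Kahan}.

\section{Strategy and notations}

\subsection{Approximate operator}

On $\mathbb R^d$, the Fourier transform in $x$ turns $P$ into the family
\[ P_\xi=i\xi\cdot v-\tfrac12\Delta_S\qquad\text{on }L^2(\mathbb S^{d-1}). \]
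On the hemisphere $v\cdot\hat\xi>0$ we use the coordinate
\[ \theta=|\xi|^{1/4}\big(v-(v\cdot\hat\xi)\hat\xi\big)\in\xi^\perp . \]
Then $\xi\cdot v=|\xi|(1-|\xi|^{-1/2}|\theta|^2)^{1/2}$ and $\Delta_S=|\xi|^{1/2}\Delta_\theta-(\theta\cdot\partial_\theta)^2-(d-2)\,\theta\cdot\partial_\theta$. Hence
\begin{equation}\label{eq:model}
P_\xi=i|\xi|+|\xi|^{1/2}\cH+\cdots,\qquad\cH=-\tfrac12\Delta_\theta+\tfrac{c^2}2|\theta|^2,
\end{equation}
where the dots stand for a series in $1,|\xi|^{-1/2},|\xi|^{-1},\dots$ of differential operators with polynomial coefficients.

Let $\cE=\cE(\xi^\perp)$ be the space of polynomials multiplied by $e^{-c|\theta|^2/2}$. It is dense in $L^2$. It is the direct sum of the spaces
\[ \cE_k=\big\{f(c\theta-\partial_\theta)e^{-c|\theta|^2/2}:\ f\text{ a homogeneous polynomial of degree }k\big\}, \]
and $\cH=c\mu_k$ on $\cE_k$. These spaces are orthogonal for the \emph{bilinear} form $\int\varphi\psi\,d\theta$, which is therefore nondegenerate on each of them.

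\subsection{A bundle for the first bands}

Fix $n\geq0$, and identify vectors with covectors. Let $E_x$ be the space of complex homogeneous polynomials of degree $n$ on $T_xM$. The formula
\[ \Phi f=f(\hat\xi+c\theta-\partial_\theta)\,e^{-c|\theta|^2/2} \]
defines an isomorphism $\Phi=\Phi(x,\hat\xi)$ from $E_x$ onto $\cE_{\leq n}=\cE_0\oplus\dots\oplus\cE_n$. Let $\mathsf n_k(x,\hat\xi)$ be the projection of $E_x$ onto $\Phi^{-1}\cE_k$ along the other summands. Then $\cH\Phi=\Phi\mathsf h$, with $\mathsf h=c\sum_k\mu_k\mathsf n_k$.

On the bundle $E$ we set $\Lambda=(\nabla^*\nabla)^{1/2}$. We write $\Psi^m$ for the pseudodifferential operators on $E$ whose symbols expand in homogeneous terms of degrees $m,m-\frac14,m-\frac12,\dots$ The letter $\cK$ denotes operators with smooth kernels, between any of the spaces involved. Choose classical operators $N_0,\dots,N_n$ of order $0$, with principal symbols $\mathsf n_k$ and sum $I$, and put
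\[ A_0=i\Lambda+c\Lambda^{1/2}\sum_{k\leq n}\mu_kN_k,\qquad\nu=\frac{\mu_n+1/2}{\sqrt2}. \]

\subsection{Outline}

We will prove that the part of $\Sigma$ lying in $|\Re z|<\nu\sqrt{\Im z}$ is the spectrum of an operator in $A_0+\Psi^0$, up to finitely many terms. In Section \ref{s:calculus} we intertwine $P$ with such an operator modulo $\cK$. In Section \ref{s:approx} we show that nothing else contributes to this region. In Section \ref{s:reduction} we remove the smoothing errors. Theorems \ref{A} and \ref{B} follow in Section \ref{s:eigenvalues}, and Theorems \ref{C} and \ref{D} in Section \ref{s:traces}. The basic properties of $P$ are collected in Appendix \ref{app:reg}.

\section{Symbol calculus}\label{s:calculus}

\subsection{Symbols}

\begin{definition}
We denote by $\cS^m$ the space of smooth functions $a(x,\xi,v)\in E_x^*$, where $\xi\in T_xM$ and $v\in S_xM$, that have an expansion
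\[ a\sim\sum_{j\geq0}|\xi|^{m+(d-1)/8-j/4}\,a_j(x,\hat\xi,\theta). \]
Here $a_j(x,\hat\xi,\cdot)$ is a linear map $E_x\to\cE(\xi^\perp)$, smooth in $(x,\hat\xi)$ and of bounded degree. Each term is smoothly cut off to $|\xi|>1$ and $v\cdot\hat\xi>1/2$. The expansion means that, for every $N$, a long enough partial sum differs from $a$ by $O(|\xi|^{-N})$ together with $N$ derivatives. We call $a_0$ the leading coefficient.
\end{definition}

The power $(d-1)/8$ makes the $L^2(S_xM)$ norm of $a$ of size $|\xi|^m$. Borel summation holds in these classes. Multiplication by a smooth function of $(x,v)$ preserves $\cS^m$, by Taylor expansion at $v=\hat\xi$. So does the derivative $\nabla_v$ obtained by parallel transport of $(\xi,v,E_x)$ in the direction $v$. A derivative in $\xi$ maps $\cS^m$ to $\cS^{m-3/4}$. To leading order it acts as $-|\xi|^{-3/4}\partial_\theta$ in the directions of $\xi^\perp$, and as $0$ in the radial direction.

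For a section $f$ of $E$ and $w\in T_xM$, let $f_x(w)\in E_x$ be the parallel transport of $f(\exp_xw)$, multiplied by a fixed radial cutoff equal to $1$ near $w=0$. Define
\[ \Op(a)f(x,v)=(2\pi)^{-d}\int a(x,\xi,v)\widehat{f_x}(\xi)\,d\xi . \]
Trivialise $SM$ locally by an orthonormal frame. Then $a$ is a symbol of order $m$ and type $(\frac34,\frac14)$ with values in the operators $E_x\to L^2(\mathbb S^{d-1})$. By the usual change of variables, valid for this type, $\Op(a)$ is a pseudodifferential operator in the same class, with principal symbol $a$. In particular it is bounded on $L^2$ when $m=0$. Since vertical derivatives only raise the order, $\Op(a)$ and its transpose preserve smooth functions.

\subsection{Composition}

For an operator $Y$ on $T_xM$ with full symbol $\sigma(w,\xi)$, write
\[ a\#Y\sim\sum_\alpha\frac1{\alpha!}\,\partial_\xi^\alpha a\;D_w^\alpha\sigma(0,\xi). \]
For $A\in\Psi^m$, let $A^x$ be $A$ written in normal coordinates at $x$, with $E$ trivialised by radial parallel transport. Let $\rho(w)=\langle R(\hat\xi,w)w,\hat\xi\rangle$. This quadratic form vanishes on $\hat\xi$ and has trace $\Ric(\hat\xi,\hat\xi)$.

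\begin{lemma}\label{l:comp}
Modulo $\cK$, we have
\[ \Op(a)A=\Op(a\#A^x),\qquad P\Op(a)=\Op\big(-\tfrac12\Delta_Va+\nabla_va+a\#Y^{x,v}\big), \]
where $Y^{x,v}$ is a differential operator with symbol
\begin{equation}\label{eq:Y}
i\xi\cdot v-\tfrac i3\langle R(v,w)w,\xi\rangle+O(|w|^3|\xi|)+O(|w|).
\end{equation}
Moreover, the symbol of $(\Lambda^s)^x$ is
\begin{equation}\label{eq:Lambda}
|\xi|^s\Big(1+\tfrac s6\rho(w)+O(|w|^3)+O(|w||\xi|^{-1})+O(|\xi|^{-2})\Big).
\end{equation}
\end{lemma}

\begin{proof}
By definition, $\Op(a)f(x,v)$ is the value at $w=0$ of the Fourier multiplier $a(x,D_w,v)$ applied to $f_x$. The convolution kernel of this multiplier is smooth off $w=0$, so only the germ of $f_x$ at $0$ matters modulo $\cK$. The first identity is thus the standard composition formula, with $(x,v)$ as parameters.

The operator $\Delta_V$ acts on $a$ only. To compute $X$, move $x$ along the geodesic directed by $v$, and transport $v$, $w$, $\xi$ and $E_x$ in parallel. The derivative of $a$ is $\nabla_va$. The derivative of $f_x$ is $Y^{x,v}f_x$, for a first order operator $Y^{x,v}$. Its zeroth order part comes from the curvature of $E$ and is $O(|w|)$. Its vector field is $(d\exp_x)_w^{-1}\mathsf J(1)$, where $\mathsf J$ is the Jacobi field along $s\mapsto\exp_x(sw)$ with $\mathsf J(0)=v$ and $\mathsf J'(0)=0$. In a parallel frame, up to $O(|w|^3)$,
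\[ \mathsf J(1)=v-\tfrac12R(v,w)w,\qquad(d\exp_x)_w=I-\tfrac16R(\cdot,w)w . \]
This gives \eqref{eq:Y}. The second expansion also shows that the squared norm of the covector $\xi$ at $w$ is $|\xi|^2(1+\frac13\rho(w)+O(|w|^3))$. The first order coefficients of $(\nabla^*\nabla)^x$ vanish at $w=0$, and \eqref{eq:Lambda} follows from the symbolic construction of powers.
\end{proof}

Combining the lemma with \eqref{eq:model}, we obtain the following rule. Let $a\in\cS^m$ consist of a single term, with coefficient $a_0$, and let $A\in A_0+\Psi^0$. Then
\begin{equation}\label{eq:rule}
P\Op(a)-\Op(a)A=\Op\big(|\xi|^{m+(d-1)/8+1/2}(\cH a_0-a_0\mathsf h)+r\big)\bmod\cK,\qquad r\in\cS^m.
\end{equation}
Indeed, the only other term of order above $m$ would involve a first $w$-derivative of the principal symbol of $A^x$, and this vanishes at $w=0$.

\subsection{Intertwining operators}

For $u\in L^2(S_xM)$, let $\pi_\xi u$ be the linear form $f\mapsto|\xi|^{(d-1)/8}\int u\,\Phi f\,dv$ on $E_x$, with the same cutoff as above.

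\begin{proposition}\label{p:UV}
There are pseudodifferential operators $U:L^2(M;E)\to L^2(SM)$ and $V:L^2(SM)\to L^2(M;E)$, of order $0$ and type $(\frac34,\frac14)$, which preserve smooth functions together with their transposes, and such that
\[ VU=I,\qquad A:=VPU\in A_0+\Psi^0,\qquad PU-UA\in\cK,\qquad VP-AV\in\cK. \]
In local coordinates, the symbol $\mathsf v$ of $V$ satisfies, for large $|\xi|$,
\begin{equation}\label{eq:vpi}
|\pi_\xi u|\leq C|\mathsf v(x,\xi)u|+C|\xi|^{-1/4}\|u\|.
\end{equation}
If $n=0$, then $A-\lambda(\Lambda)$ belongs to $\Psi^{-1/2}$ and has principal symbol $iq$.
\end{proposition}

\begin{proof}
\emph{Construction of $U$.} Start with $A=A_0$ and the symbol $a\in\cS^0$ whose only coefficient is $\Phi$. By \eqref{eq:rule}, the error $P\Op(a)-\Op(a)A$ has its symbol in $\cS^0$.

Suppose the error has a symbol in $\cS^m$, $m\leq0$, with leading coefficient $e$. Add to $a$ a term of $\cS^{m-1/2}$ with coefficient $a'$, and add to $A$ an operator of $\Psi^m$ with principal symbol $|\xi|^m\alpha(x,\hat\xi)$. The leading coefficient of the error becomes
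\[ e+\cH a'-a'\mathsf h-\Phi\alpha. \]
Split $e=e_{\leq n}+e_{>n}$ according to $\cE=\bigoplus\cE_k$, and take $\alpha=\Phi^{-1}e_{\leq n}$. The matrix $\mathsf h$ is diagonalisable with eigenvalues $c\mu_k$, $k\leq n$. So the equation $\cH a'-a'\mathsf h=-e_{>n}$ has a unique solution with values in $\bigoplus_{k>n}\cE_k$, and it is smooth in $(x,\hat\xi)$. The new error is in $\cS^{m-1/4}$. Borel summation yields $U=\Op(a)$ and $A\in A_0+\Psi^0$ with $PU-UA\in\cK$.

\emph{The case $n=0$.} We start instead from the symbol $a^\flat\in\cS^0$ of Appendix \ref{app:flat}. It depends only on $|\xi|$ and $v\cdot\hat\xi$, so $\nabla_va^\flat=0$. Its leading coefficient is $\varphi=e^{-c|\theta|^2/2}$, and
\[ P_\xi a^\flat=\big(\lambda(|\xi|)+\bar c\,b_1|\xi|^{-1/2}\big)a^\flat\mod\cS^{-1}. \]
Take $A=\lambda(\Lambda)+\bar c\,b_1\Lambda^{-1/2}$, with $\Lambda^{-1/2}=0$ on constants. By \eqref{eq:Y} and \eqref{eq:Lambda}, the error is in $\cS^{-1/2}$. Its leading part comes from the terms quadratic in $w$, and has coefficient
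\[ e=\big(\tfrac i3+\tfrac i6\big)\rho(\partial_\theta)\varphi . \]
Since $\int\varphi\,\partial_j\partial_l\varphi=-\frac c2\delta_{jl}\int\varphi^2$, the next step of the iteration gives $\alpha=-\frac{ic}4\Ric(\hat\xi,\hat\xi)$. As $\bar c=ic$, the principal symbol of $A-\lambda(\Lambda)$ is $iq$.

\emph{Construction of $V$.} Let $J$ be the involution $v\mapsto-v$. For the bilinear pairings, the transpose of $P$ is $JPJ$. Hence $V_0=U^tJ$ satisfies $V_0P=A^tV_0$ modulo $\cK$. Its principal symbol is $(-1)^n\pi_\xi$. The operator $G=V_0U$ is elliptic of order $0$, because the bilinear form is nondegenerate on $\cE_{\leq n}$, and $GA=A^tG$ modulo $\cK$. Let $V_1$ be the product of a parametrix of $G$ with $V_0$. Then $V_1U=I$ and $V_1P=AV_1$ modulo $\cK$, and the symbol of $V_1$ satisfies \eqref{eq:vpi}.

In particular, $U$ has closed range and a finite-dimensional kernel made of smooth sections. Its range has infinite codimension, since the principal symbol of $UV_1$ has finite rank. We may therefore make $U$ injective by adding a finite rank element of $\cK$. Then $U^*U$ is elliptic and invertible, and
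\[ V=V_1+(I-V_1U)(U^*U)^{-1}U^* \]
satisfies $V-V_1\in\cK$ and $VU=I$. Finally we replace $A$ by $VPU$, which differs from it by an element of $\cK$.
\end{proof}

\section{Study of the approximation}\label{s:approx}

In this section $z=i\omega+\zeta\sqrt\omega$, where $\zeta\in[-\nu,\nu]$ and $\omega$ is large. Constants do not depend on $z$.

\begin{lemma}\label{l:flat}
For all $\xi\in\mathbb R^d$ and $u\in C^\infty(\mathbb S^{d-1})$,
\[ \|u\|\leq C\omega^{-1/2}\|(P_\xi-z)u\|+C\,\mathbf 1_{\omega/2\leq|\xi|\leq2\omega}\,|\pi_\xi u|. \]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of data with $\omega\to\infty$ and $\|u\|=1$ along which both terms on the right tend to $0$. Put $\varepsilon=\omega^{-1/4}$ and $F=\omega^{-1/2}(\xi\cdot v-\omega)$, so that
\begin{equation}\label{eq:resc}
-\tfrac12\varepsilon^2\Delta_Su+iFu-\zeta u=:f\longrightarrow0\quad\text{in }L^2.
\end{equation}
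Pairing with $u$ and taking real parts shows that $\varepsilon\|\nabla u\|$ is bounded.

\emph{A local estimate.} Consider a cap $B$ with centre $v_0$, parametrised by
\[ v=\varepsilon y+(1-\varepsilon^2|y|^2)^{1/2}v_0,\qquad y\in v_0^\perp,\ |y|<1. \]
On $B$, the function $F$ is a linear combination of $1$, the $y_j$, and $\varepsilon^{-2}(1-(1-\varepsilon^2|y|^2)^{1/2})$. These functions form a uniformly independent family for $\varepsilon\leq1/2$, and the last one tends to $|y|^2/2$ as $\varepsilon\to0$. We claim that for every $\eta>0$ there is $K$ such that $\sup_B|F|\geq K$ implies
\[ \|u\|_B^2\leq\eta\big(\|u\|_B^2+\varepsilon^2\|\nabla u\|_B^2+\|f\|_B^2\big). \]
If not, we get solutions of \eqref{eq:resc} on the unit ball in $y$ that are normalised in $L^2$ and bounded in $H^1$, with bounded right-hand sides and $\sup|F|\to\infty$. Then $Fu$ is bounded in $H^{-1}$. Along a subsequence, $u$ converges in $L^2$ to some $u_\infty\neq0$, and $F/\sup|F|$ converges uniformly to a nonzero analytic function $F_\infty$. We find $F_\infty u_\infty=0$, which is absurd.

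\emph{Tightness.} Cover the sphere by such caps, with bounded overlap. By the claim, all the mass of $u$ except $O(\eta)$ lies on caps where $|F|\leq K$. On these caps the coefficients of $F$ are $O(K)$, that is,
\[ \xi\cdot v_0=\omega+O(K\omega^{1/2}),\qquad|\xi-(\xi\cdot v_0)v_0|=O(K\omega^{3/4}). \]
It follows that $\omega^{-1/2}(|\xi|-\omega)$ is bounded and that $|v_0-\hat\xi|=O(K\varepsilon)$.

\emph{The limit.} Rotate so that $\hat\xi$ is fixed. In the variable $\theta$, the normalised functions $u$ are tight in $L^2$ and bounded in $H^1_{\mathrm{loc}}$. Along a subsequence, they converge in $L^2(\mathbb R^{d-1})$ to some $u_\infty\neq0$, while $\zeta$ converges and $\omega^{-1/2}(|\xi|-\omega)\to\tau$. By \eqref{eq:model},
\[ \cH u_\infty=(\zeta-i\tau)u_\infty \]
in the sense of tempered distributions. For $k>n$ we have $\Re(c\mu_k)>\nu\geq\zeta$, so $\int u_\infty\varphi=0$ for all $\varphi\in\cE_k$. The same holds for $k\leq n$, because $\pi_\xi u\to0$. Since $\cE$ is dense, $u_\infty=0$, a contradiction.
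\end{proof}

\begin{proposition}\label{p:apriori}
If $u\in C^\infty(SM)$ and $Vu=0$, then $\|u\|\leq C\omega^{-1/2}\|(P-z)u\|$.
\end{proposition}

\begin{proof}
Set $\mathcal N=\|u\|+\omega^{-1/2}\|(P-z)u\|$. From $\Re\langle Pu,u\rangle=\frac12\|\nabla_Vu\|^2$ and the subelliptic estimate \eqref{eq:RS}, we get
\[ \|\nabla_Vu\|\leq C\omega^{1/4}\mathcal N,\qquad\|u\|_{H^{1/2}}\leq C\omega^{1/2}\mathcal N. \]

Let $r=\omega^{-1/3}$. Choose functions $\chi_j$ on $M$, supported in balls $B(x_j,r)$, with $\sum\chi_j^2=1$ and $\partial^\alpha\chi_j=O(r^{-|\alpha|})$, such that the doubled balls have bounded overlap. Write $u_j=\chi_ju$ as a function of $(y,v)\in\mathbb R^d\times\mathbb S^{d-1}$, using normal coordinates at $x_j$ and a radially parallel frame. Then $\sum\|u_j\|^2$ is comparable to $\|u\|^2$. With $P^\flat=v\cdot\partial_y-\frac12\Delta_S$, we have, uniformly in $j$,
\begin{equation}\label{eq:freeze}
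P-P^\flat=\partial_y\circ O(|y|^2)+O(|y|)\nabla_V+O(|y|).
\end{equation}
Let $\mathsf L$ be the Fourier projection onto $|\xi|\leq\omega^{9/8}$. Let $\psi\in C_c^\infty(\mathbb R^d\setminus0)$ equal $1$ for $1/2\leq|\xi|\leq2$. Let $\mathsf v_j$ be the symbol of $V$ in the $j$-th chart. Lemma \ref{l:flat}, inequality \eqref{eq:vpi} and Plancherel's theorem give
\[ \|u_j\|\leq C\|(1-\mathsf L)u_j\|+C\omega^{-1/2}\|\mathsf L(P^\flat-z)u_j\|+C\|\psi(D/\omega)\mathsf v_j(0,D)u_j\|. \]
We bound the $\ell^2$ norm in $j$ of each of the three terms.

By interpolation between $L^2$ and $H^1$, we have $\sum\|u_j\|_{H^{1/2}}^2\leq C\|u\|^2_{H^{1/2}}+Cr^{-1}\|u\|^2$. So the first term contributes at most $C\omega^{-9/16}\omega^{1/2}\mathcal N=C\omega^{-1/16}\mathcal N$.

Next, $[P,\chi_j]=O(r^{-1})$ and $\|\mathsf L\partial_y\|\leq\omega^{9/8}$. By \eqref{eq:freeze}, the second term contributes at most
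\[ C\omega^{-1/2}\Big(\|(P-z)u\|+\big(r^{-1}+r^2\omega^{9/8}+r\omega^{1/4}\big)\mathcal N\Big)
\leq C\omega^{-1/2}\|(P-z)u\|+C\omega^{-1/24}\mathcal N. \]

For the third term, since $Vu=0$, we must estimate the action on $u$ of
\[ \psi(D/\omega)\mathsf v_j(0,D)\chi_j-\psi(D/\omega)\chi_jV. \]
This operator lives at frequency $\omega$, in the calculus of type $(\frac34,\frac13)$. Its symbol is
\[ \psi(\xi/\omega)\chi_j(y)\big(\mathsf v_j(0,\xi)-\mathsf v_j(y,\xi)\big)+O(\omega^{-3/4}r^{-1}), \]
which is $O(r\omega^{1/4})=O(\omega^{-1/12})$ in that class. Its symbolic expansion is supported in $B(x_j,r)$. By $L^2$ boundedness and pseudolocality, the third term is at most
\[ C\omega^{-1/12}\|\mathbf 1_{B(x_j,2r)}u\|+O(\omega^{-\infty})\|u\|. \]
There are $O(r^{-d})$ indices $j$, so it contributes at most $C\omega^{-1/12}\|u\|$.

Altogether $\|u\|\leq C\omega^{-1/2}\|(P-z)u\|+C\omega^{-1/24}\|u\|$, and the last term is absorbed for large $\omega$.
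\end{proof}

\section{Reduction to the base}\label{s:reduction}

Set $\lambda_k(s)=is+c\mu_k\sqrt s$. Let $\mathcal C$ be the union of the curves $\lambda_k([0,\infty))$ for $0\leq k\leq n$.

\begin{lemma}\label{l:resA}
Let $A\in A_0+\Psi^0$. There is $C$ such that, whenever $\operatorname{dist}(z,\mathcal C)\geq C$, the operator $A-z$ is invertible and $\|(A-z)^{-1}\|\leq C/\operatorname{dist}(z,\mathcal C)$.
\end{lemma}

\begin{proof}
We have $N_kA-\lambda_k(\Lambda)N_k\in\Psi^0$. By the spectral theorem for $\Lambda$,
\[ \operatorname{dist}(z,\mathcal C)\,\|N_kf\|\leq\|(\lambda_k(\Lambda)-z)N_kf\|\leq C\|(A-z)f\|+C\|f\|. \]
Sum over $k$, and use that $A-z$ is elliptic of index $0$.
\end{proof}

\begin{theorem}\label{t:reduction}
Let $A$ be as in Proposition \ref{p:UV}. There is $\widetilde A\in A+\cK$ whose eigenvalues coincide with those of $P$ in $\{\Im z>0,\ |\Re z|<\nu\sqrt{\Im z}\}$, multiplicities included, up to finitely many terms.
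\end{theorem}

\begin{proof}
\emph{Decoupling.} The projection $\Pi=UV$ satisfies $[P,\Pi]\in\cK$. Hence
\[ P_0=\Pi P\Pi+(I-\Pi)P(I-\Pi) \]
differs from $P$ by an element of $\cK$. So $P_0$ has compact resolvent and admits $C^\infty$ as a core. It commutes with $\Pi$, and on the range of $\Pi$ it is conjugate to $A$.

For $R$ large, let
\[ \Omega=\{\Im z>R,\ |\Re z|<\nu\sqrt{\Im z}\}. \]
We choose $R$ so that no eigenvalue of $P$ or $P_0$ lies on the horizontal side. By Proposition \ref{p:apriori}, the restriction of $P_0$ to $\ker\Pi=\ker V$ has a resolvent of norm $O(|z|^{-1/2})$ throughout $\overline\Omega$. By Lemma \ref{l:resA}, $A$ has a resolvent of norm $O(|z|^{-1/2})$ for large $z$ outside $\Omega$. Thus the resolvent of $P_0$ is $O(|z|^{-1/2})$ on $\partial\Omega$. By a Neumann series, so is that of $P$.

\emph{The spectral projection.} Let $Z$ be $P$ or $P_0$. The identity $(z-Z)^{-1}=z^{-1}+z^{-1}(z-Z)^{-1}Z$ and estimate \eqref{eq:powers} show that $(z-Z)^{-1}$ is $O(|z|^{-1})$ on $\partial\Omega$, as an operator $C^\infty\to C^\infty$. The same holds for its adjoint. For smooth $u$ we may then define
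\[ \Pi_Zu=\frac1{2\pi i}\int_{\partial\Omega}\big((z-Z)^{-1}-z^{-1}\big)u\,dz, \]
the integrand being $O(|z|^{-2})$ in $C^\infty$. The resolvent identity, applied on $\partial\Omega$ and on a nearby contour, gives $\Pi_Z^2=\Pi_Z$. The operator $\Pi_Z$ commutes with $Z$. It fixes the root vectors whose eigenvalue is in $\Omega$, and it annihilates the other root vectors.

For $Z=P_0$, close the contour inside $\Omega$ on $\ker\Pi$, and outside $\Omega$ on the range of $\Pi$. We find $\Pi_{P_0}=U(I-F)V$, where $F\in\cK$ is the Riesz projection of $A$ for its finitely many eigenvalues outside $\Omega$. Moreover,
\[ \Pi_P-\Pi_{P_0}=\frac1{2\pi i}\int_{\partial\Omega}(z-P)^{-1}(P-P_0)(z-P_0)^{-1}dz, \]
and this integrand is $O(|z|^{-2})$ in $\cK$. Therefore $\Pi_P\in UV+\cK$, and in particular $\Pi_P$ is bounded on $L^2$. The restriction of $P$ to its range $\mathcal B$ has spectrum $\Sigma\cap\Omega$, with the same multiplicities.

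\emph{Conjugation.} The map $V:\mathcal B\to L^2(M;E)$ has $\Pi_PU$ as a two-sided inverse modulo $\cK$. It is thus Fredholm, with smooth kernel and cokernel. Let $\iota$ be its index.

If $\iota\leq0$, a smooth finite rank perturbation of $V$ is an isomorphism $\mathcal B\oplus\mathbb C^{-\iota}\to L^2(M;E)$, whose inverse is $\Pi_PU$ modulo $\cK$. It conjugates $P|_{\mathcal B}\oplus0$ to an operator $\widetilde A\in VPU+\cK$, as required.

If $\iota>0$, the same argument conjugates $P|_{\mathcal B}$ to a smoothing perturbation of $A\oplus0$ on $L^2(M;E)\oplus\mathbb C^\iota$. After multiplication by $-i$, Lemma \ref{l:match} below shows that this operator has infinitely many eigenvalues. Increasing $R$ removes root spaces from $\mathcal B$ and lowers $\iota$ by their dimension, which brings us back to the first case.
\end{proof}

\section{Eigenvalue asymptotics}\label{s:eigenvalues}

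The operators at hand are not normal, and their eigenvalues are much closer to one another than the size of the perturbation. The next lemma pairs them nonetheless, at the cost of a logarithm.

\begin{lemma}\label{l:match}
Let $H\geq1$ be self-adjoint with compact resolvent and eigenvalues $h_1\leq h_2\leq\cdots$, where $h_j\asymp j^\kappa$ for some $\kappa>0$. Let $WH^{-s}$ be bounded, with $0\leq s<1$. Then $H+W$ has infinitely many eigenvalues $w_j$. When ordered by real part, they satisfy $w_j=h_j+O(h_j^s\log j)$.
\end{lemma}

\begin{proof}
Let $Z_0$ be a Hermitian matrix and $Z$ an arbitrary one. In a suitable orthonormal basis, $Z=D+N$ with $D$ diagonal and $N$ strictly upper triangular. Then $N$ is the strict upper part of $(Z-Z_0)-(Z-Z_0)^*$. By Matsaev's theorem \cite[Ch.~III, \S6]{GK}, triangular truncation has norm at most $Cp$ on the Schatten class of exponent $p\geq2$, in every dimension. Hence
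\[ \|\Re D-Z_0\|\leq Cp\,\|Z-Z_0\|_p. \]
By Weyl's inequality, the ordered real parts of the eigenvalues of $Z$ are within this distance of the ordered eigenvalues of $Z_0$. Passing to the limit in finite rank compressions, we get the same bound for the positive real parts when $Z$ and $Z_0\geq0$ are compact, the lists being completed by zeros.

By a Neumann series, each eigenvalue $w$ of $H+W$ satisfies $|w-h_l|\leq Ch_l^s$ for some $l$. In particular $\Re w\geq-C$ and $|\Im w|\leq C(1+|\Re w|)^s$. Fix a large $j$ and put
\[ t=h_j,\qquad p=\log j,\qquad Z=(H+W+t)^{-1},\qquad Z_0=(H+t)^{-1}. \]
Then $\|Z\|\leq2/t$, so the $l$-th singular value of $Z-Z_0=-ZWZ_0$ is at most $Ct^{s-2}(1+h_l/t)^{s-1}$. Since $\sum_l(1+h_l/t)^{(s-1)p}\leq Cj$ and $j^{1/p}=e$, we obtain $\|Z-Z_0\|_p\leq Ct^{s-2}$. Also, $(w+t)^{-1}=(\Re w+t)^{-1}+O(t^{s-2})$ uniformly over the eigenvalues. So $w_j$ exists, and
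\[ \big|(\Re w_j+t)^{-1}-(2t)^{-1}\big|\leq Ct^{s-2}\log j. \]
The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Theorem \ref{t:reduction}. By Lemma \ref{l:resA}, the eigenvalues of $\widetilde A$ stay at bounded distance from $\mathcal C$. On the $k$-th curve we have $\Re z=\mu_k\sqrt{\Im z/2}+O(1)$ at infinity. As $n$ is arbitrary, this proves the first two assertions. It also shows that the spectrum of $\widetilde A$ is $\Sigma_0\cup\dots\cup\Sigma_n$, up to finitely many terms.

Now apply Lemma \ref{l:match} to $-i\widetilde A+1$, with $H=\Lambda+1$ and $s=1/2$. The number of eigenvalues of $\widetilde A$ with $\Im z\leq R$ is asymptotic to the counting function of $\Lambda$ on $E$. By Weyl's law, this is asymptotic to
\[ \binom{n+d-1}n\frac{|B^d|\operatorname{Vol}(M)}{(2\pi)^d}R^d. \]
It remains to subtract the same formula for $n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
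Take $n=0$, so that $\widetilde A=\lambda(\Lambda)+A'$, where $A'\in\Psi^{-1/2}$ has principal symbol $iq$. With $\beta=-ic\mu_0/2$, we have
\[ -i\lambda(k)+\beta^2+ib_0=(\sqrt k+\beta)^2. \]
Moving finitely many eigenvalues of $\widetilde A$ changes it by an element of $\cK$. So we may assume that $-i\widetilde A+\beta^2+ib_0$ has its spectrum in the open right half-plane. This operator is elliptic with principal symbol $|\xi|$, so its principal square root $S$ is a pseudodifferential operator of order $1/2$ with principal symbol $|\xi|^{1/2}$ \cite[Ch.~8]{Kum}.

Write $S=\Lambda^{1/2}+\beta+S'$. Comparing symbols in $S^2=(\Lambda^{1/2}+\beta)^2-iA'$ shows that $S'$ has order $-1$ and that $2\Lambda^{1/2}S'$ has principal symbol $q$. Hence $(S-\beta)^2=\Lambda+Q$ with $Q$ as announced. By spectral mapping, $\lambda$ sends the large eigenvalues of $\Lambda+Q$ onto those of $\widetilde A$, with multiplicities.

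Finally, $(\Lambda+Q)^2-\Lambda^2$ has order $1/2$. Lemma \ref{l:match}, with $H=\Lambda^2+1$ and $s=1/4$, gives $k_j^2=\omega_j^2+O(\omega_j^{1/2}\log\omega_j)$. Since $\Re k_j$ is bounded below, we may take square roots.
\end{proof}

\section{Trace formulas}\label{s:traces}

Let $B=\Lambda+Q$. We use Lidskii's theorem for trace class functions of $B$; see the end of Appendix \ref{app:reg}.

\begin{proof}[Proof of Theorem \ref{C}]
Expand $e^{-tB}$ in a Dyson series. By H\"older's inequality for Schatten norms, the $l$-th term has trace norm at most $(t\|Q\|)^l\Tr(e^{-t\Lambda})/l!$. Therefore
\[ \sum_je^{-tk_j}=\Tr e^{-t\Lambda}-t\Tr\big(Qe^{-t\Lambda}\big)+O(t^{2-d}). \]
The first term is real. By the local Weyl law,
\[ t^{d-1/2}\Tr\big(Qe^{-t\Lambda}\big)\longrightarrow(2\pi)^{-d}\,\Gamma(d-\tfrac12)\int_{SM}q. \]
The first assertion follows, since $\Im c=-1/\sqrt2$ and the mean of $\Ric$ over a fibre is $\operatorname{Scal}/d$.

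Next write $e^{-itB}=e^{-it\Lambda}W(t)$, so that $W'=-ie^{it\Lambda}Qe^{-it\Lambda}W$ and $W(0)=I$. By Egorov's theorem, the $l$-th term in the Dyson series of $W$ is a smooth family of pseudodifferential operators of order $-l/2$. The remainder after $l$ terms gains $l/2$ derivatives. Hence $W(t)-I$ is a smooth family of order $-1/2$.

Thus $e^{-itB}$ is a Fourier integral operator with the same canonical relation as $e^{-it\Lambda}$, and their difference has order lower by $1/2$. The computation of the trace in \cite{DG} now applies. The wave front set argument gives smoothness on $(0,\infty)\setminus\mathcal L$. At a nondegenerate length, stationary phase \cite[Theorem 4.5]{DG} gives \eqref{eq:DG} for $\Lambda$, and the lower order operator adds $O(\tau^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Appendix \ref{app:reg}, we have $|z|\leq C(1+\Re z)^2$ on $\Sigma$, and the counting function of $\Sigma$ grows at most polynomially. Differentiating \eqref{eq:trace} gives $|\Theta^{(l)}(t)|\leq C^{l+1}(2l)!$, locally uniformly in $t>0$. This is the Gevrey bound of order $2$.

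Suppose that $\Theta$ is of Gevrey class $s\in(1,2)$ near $T$. Choose a cutoff $\chi$ of the same class, supported close to $T$, with $\chi(T)=1$. Write $\widetilde\phi(\zeta)=\int\phi(t)e^{t\zeta}dt$. If $\phi$ is of Gevrey class $s$ with compact support in $(0,\infty)$, integration by parts gives
\begin{equation}\label{eq:PW}
|\widetilde\phi(\zeta)|\leq C\exp\big(C\max(\Re\zeta,0)-\delta|\zeta|^{1/s}\big)
\end{equation}
for some $\delta>0$. Since $\Re\lambda(\tau)=O(\sqrt\tau)$ and $1/s>1/2$, the choice $\phi=\chi\Theta$ yields
\[ I(\tau):=\sum_{z\in\Sigma}\widetilde\chi\big(\lambda(\tau)-z\big)=\widetilde{\chi\Theta}\big(\lambda(\tau)\big)=O(\tau^{-\infty}). \]

We now evaluate $I(\tau)$ in another way. By Theorem \ref{A}, we have $\Re z\geq\mu_0\sqrt{|\Im z|/2}-C$ on $\Sigma$. So $\zeta=\lambda(\tau)-z$ satisfies $\Re\zeta\leq C(1+|\zeta|)^{1/2}$. By \eqref{eq:PW}, the eigenvalues with $|\zeta|\geq\tau^{1/4}$ contribute $O(\tau^{-\infty})$.

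The remaining eigenvalues lie in the first band. They are of the form $\lambda(k_j)$, with $y=\tau-k_j=O(\tau^{1/4})$ and $\Im y$ bounded. For them, $\zeta=iy+\mu_0c(\sqrt\tau-\sqrt{\tau-y})$, and Taylor's formula gives
\[ e^{t\zeta}=e^{ity}\sum_{l<N}\tau^{-l/2}p_l(t,y)+O(\tau^{-N/4}), \]
where the $p_l$ are polynomials and $p_0=1$. Integrating by parts,
\[ \widetilde\chi(\zeta)=\sum_{l<N}\tau^{-l/2}\,\widetilde\chi_l(iy)+O(\tau^{-N/4}), \]
where $\chi_0=\chi$ and each $\chi_l$ is smooth and supported in $\operatorname{supp}\chi$. There are $O(\tau^d)$ such eigenvalues, and we take $N=4d+2$. As each $\widetilde\chi_l(iy)$ decays rapidly, the sum may be extended to all $j$ with an error $O(\tau^{-\infty})$. Applying \eqref{eq:DG} to each $\chi_l$, we conclude that $I(\tau)=e^{iT\tau}\mathsf a_T+O(\tau^{-1/2})$. This contradicts $\mathsf a_T\neq0$.
\end{proof}

\appendix

\section{Qualitative regularity}\label{app:reg}

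We use the following theorem of Rothschild and Stein \cite[Theorem 18]{RS}. Give weight $2$ to a vector field $Y_0$ and weight $1$ to $Y_1,\dots,Y_m$, and suppose that their brackets of weight at most $r$ span the tangent space. If $f\in L^2_{\mathrm{loc}}$ and $(Y_0+\sum Y_j^2)f\in H^s_{\mathrm{loc}}$ with $s\geq0$, then $f\in H^{s+2/r}_{\mathrm{loc}}$.

In a local orthonormal frame, $\Delta_V=\sum Y_j^2$, where the $Y_j$ are the infinitesimal rotations. Modulo vertical fields, the brackets $[Y_j,X]$ span the horizontal directions orthogonal to $v$, and $\sum[Y_j,[Y_j,X]]=-(d-1)X$. So the theorem applies to $\partial_t+P$ on $\mathbb S^1\times SM$, with $r=4$. This is the filtration of \cite{Per}. By the closed graph theorem we get a global estimate. Applying it to $e^{-i\omega t}u$ gives
\begin{equation}\label{eq:RS}
|\omega|^{1/2}\|u\|+\|u\|_{H^{1/2}}\leq C\|(P-i\omega)u\|+C\|u\|,
\end{equation}
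first for integer $\omega$, and then for real $\omega$. Iterating the gain of regularity, we find for every $s$ an integer $N$ such that
\begin{equation}\label{eq:powers}
\|u\|_{H^s}\leq C\sum_{l\leq N}\|Z^lu\|,
\end{equation}
where $Z$ is $P$, $P^*$, or a perturbation of either by an element of $\cK$.

The operators $P$ and $P^*$ are accretive on $C^\infty$ and hypoelliptic. Hence the closure of $P$ is maximal accretive. By \eqref{eq:RS}, its resolvent maps $L^2$ to $H^{1/2}$, so it belongs to a Schatten class. By Weyl's inequality, the counting function of $\Sigma$ grows at most polynomially. Applying \eqref{eq:RS} to an eigenfunction gives $|z|\leq C(1+\Re z)^2$ on $\Sigma$.

Suppose a compact operator commutes with a compact resolvent. Its root spaces for nonzero eigenvalues are finite-dimensional and invariant under that resolvent, so they are spanned by root vectors of the latter. Thus the spectral mapping property holds with multiplicities for the functions of $P$ and $B$ used above. Since $e^{-tP}$ has the smooth kernel $(p,p_0)\mapsto u_t(p_0,p)$, Lidskii's theorem gives \eqref{eq:trace}. Conversely, $\int_1^\infty\Theta(t)e^{-st}dt=\sum_ze^{-s-z}/(s+z)$ continues meromorphically, and its poles and residues determine $\Sigma$.

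\section{The flat ground state}\label{app:flat}

Put $s=1-v\cdot\hat\xi$ and $\kappa=c|\xi|^{1/2}$. On functions of $s$,
\[ P_\xi=i|\xi|+\kappa^2s-s(1-s/2)\,\partial_s^2-\mu_0(1-s)\,\partial_s. \]
The function $\exp(-\int_0^sy)$ is an eigenfunction, with eigenvalue $i|\xi|+\mu_0y(0)$, exactly when
\[ (1-s/2)(y^2-y')=\kappa^2+\mu_0\,\frac{(1-s)y-y(0)}s . \]
This equation has a formal solution $y=\kappa y_0+y_1+\kappa^{-1}y_2+\cdots$, with $y_0=(1-s/2)^{-1/2}$. Each coefficient is smooth on $[0,1]$ and is determined by the previous ones. In particular,
\[ 2y_0y_1=y_0'+\mu_0y_0^2\,\frac{(1-s)y_0-1}s,\qquad2y_0y_2=y_1'-y_1^2+\mu_0y_0^2\,\frac{(1-s)y_1-y_1(0)}s. \]
From these we obtain
\[ y_1=\frac{5-3d}{16}+\frac{19-11d}{128}\,s+O(s^2),\qquad y_2(0)=\frac{2d^2-13d+17}{256}. \]
So the formal eigenvalue is $\lambda(|\xi|)+\bar c\,b_1|\xi|^{-1/2}+O(|\xi|^{-1})$. Now substitute $s=1-(1-|\xi|^{-1/2}|\theta|^2)^{1/2}$ in $|\xi|^{(d-1)/8}\exp(-\int_0^sy)$ and expand in powers of $|\xi|^{-1/2}$. Every coefficient belongs to $\cE$, and the first is $e^{-c|\theta|^2/2}$. A Borel sum of this series is the symbol $a^\flat$ used in Proposition \ref{p:UV}.

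\end{document}
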